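# Quasi-polynomial profile or partition growth: a dichotomy for hereditary classes of relational structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a hereditary class of finite structures in a finite relational signature of arity at most $r\ge2$. We prove that the number of its $n$-element members, up to isomorphism, is either eventually a quasi-polynomial or at least $n^{-O(1)}p(\lfloor n/(r-1)\rfloor)$, where $p$ is the partition function. The bound is sharp up to the polynomial factor for every $r$, and the first case has a simple structural description. We also prove the conjecture of Pouzet and Thiéry on polynomially bounded profiles, including its finite kernel case, and the finite basis conjecture of Oudrar and Pouzet.

## 1. Introduction

All structures are relational, and all substructures are induced. A class $\mathscr C$ of finite structures is *hereditary* if it is closed under isomorphism and substructures. Its *profile* $\varphi_{\mathscr C}(n)$ counts its $n$-element members up to isomorphism.

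The *age* of a structure $R$ is the class of finite structures that embed in $R$. Its profile is written $\varphi_R$. The *kernel* of $R$ is the set of points whose deletion changes the age. A *monomorphic decomposition* of $R$ is a partition such that the isomorphism type of a finite substructure depends only on how many points it has in each part.

### Previous results

Pouzet showed that the profile of a structure with bounded arity or finite kernel either has polynomial growth or grows faster than every polynomial (see [Po]). Two questions arise. Is a polynomially bounded profile eventually a quasi-polynomial? How large is the gap above polynomial growth? Answers were known in the following cases.

* **Graphs.** Macpherson [Ma] obtained a gap up to $\exp(n^{1/2-\varepsilon})$ for infinite graphs. Balogh, Bollobás, Saks and Sós [BBSS] proved that a hereditary class of graphs has profile eventually quasi-polynomial or at least $p(n)$.
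* **Permutation groups.** The gap is due to Macpherson [Ma]. Quasi-polynomiality, and with it a conjecture of Cameron, is due to Falque and Thiéry [FT].
* **Tournaments and ordered structures.** The jump is from polynomial to exponential growth [BBM1, BP, BBM2, OP1, OP2].
* **Structures with a finite monomorphic decomposition.** Pouzet and Thiéry [PT] proved quasi-polynomiality.

For labelled counting, jumps in arbitrary finite signatures were established by Laskowski and Terry [LT]. Those results do not decide the unlabelled problem. For example, linear orders have labelled speed $n!$ and profile $1$.

### New results

Two disjoint tuples $\bar a,\bar b$ of a structure $A$ are **linked** if the map that sends $\bar a$ to $\bar b$ and fixes every point outside $\bar a\cup\bar b$ is an isomorphism $A\setminus\bar b\to A\setminus\bar a$. A **strand of width $t$** is a nonempty finite sequence of pairwise disjoint $t$-tuples in which consecutive terms are linked.

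**Theorem A.** *Let $\mathscr C$ be a hereditary class in a finite signature of arity at most $r$, where $r\ge2$. Exactly one of the following holds.*

1. *For some $k$, every member of $\mathscr C$ is a disjoint union of at most $k$ strands of width at most $k$. In this case*
$$\sum_n\varphi_{\mathscr C}(n)x^n=\frac{Q(x)}{(1-x)(1-x^2)\cdots(1-x^m)}\tag{1}$$
*for some $m$ and some $Q\in\mathbb Z[x]$, so the profile is eventually a quasi-polynomial.*

2. *For some $c$ and all large $n$,*
$$\varphi_{\mathscr C}(n)\ \ge\ n^{-c}\,p\!\left(\left\lfloor \tfrac n{r-1}\right\rfloor\right).\tag{2}$$

The right side of (2) is $\exp\big((\pi+o(1))\sqrt{2n/(3r-3)}\big)$.

To see that (2) is sharp, take the $r$-uniform hypergraph on $\mathbb N$ with edges $\{j(r-1),\dots,(j+1)(r-1)\}$. Its age consists of all finite disjoint unions of loose paths, so its profile is not polynomially bounded. An $n$-element member is determined by the numbers of edges in its components. Hence the profile is at most $(n+1)\,p(\lfloor n/(r-1)\rfloor)$.

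**Theorem B.** *Let $R$ be an infinite structure, in a possibly infinite signature, with bounded arity or finite kernel. If $\varphi_R$ is bounded by a polynomial, then its generating series has the form (1). In particular $\varphi_R$ is eventually a quasi-polynomial, and $\varphi_R(n)\sim an^d$ for some $a>0$ and $d\in\mathbb N$.*

This proves Conjecture 1.3 and answers Question 1.2 of [PT]. It also solves Problems 1, 3 and 4 of [Po].

**Theorem C.** *For every finite signature there is a finite set $\mathfrak A$ of structures, pairwise incomparable under embedding, such that a structure has no finite monomorphic decomposition if and only if it embeds a member of $\mathfrak A$.*

This is Conjecture 1 of [OP1], restated in [OP2]. It was known for ordered structures, graphs and tournaments.

**Corollary D.** *Let $\mathscr C$ be a hereditary class of linearly ordered structures in a finite signature of arity at most $r\ge3$. If $\varphi_{\mathscr C}$ is not polynomially bounded, then $\varphi_{\mathscr C}(n)\ge n^{-O(1)}\alpha_r^n$, where $\alpha_r>1$ satisfies $\alpha_r^r=\alpha_r^{r-1}+1$. The base $\alpha_r$ is optimal.*

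For ordered $3$-uniform hypergraphs, the exact bound is due to Hančl and Klazar [HK].

### Method

We work with Pouzet's multichains, which we call arrays. Their finite subsets factor into primes, much as in the partially commutative monoids of Cartier and Foata [CF] (Section 2). Essentially different primes that do not commute force exponential growth, and large primes force (2) (Section 3). If neither occurs, an Ehrenfeucht–Mostowski argument gives the strands (Section 4). Isomorphism is then described by finitely many systems of linear equations, which gives (1) (Section 5).

### Conventions and quoted results

A tuple has distinct entries, and we also use it to denote its set of entries. An *isomorphism over $P$* is a bijection between sets disjoint from $P$ whose extension by the identity of $P$ is an isomorphism of substructures. We write $\bar a\equiv_P\bar b$, and say that the tuples have the same *type over $P$*, if $\bar a\mapsto\bar b$ is such a map. Thus types are quantifier-free. In arity at most $r$, if $\bar a\not\equiv_P\bar b$, then $\bar a\not\equiv_H\bar b$ for some *witness* $H\subseteq P$ with $|H|<r$.

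We use Ramsey's theorem, ultraproducts and Ehrenfeucht–Mostowski models [Ho], together with three quoted results.

* **(F1)** The profile of an infinite structure is nondecreasing [Po].
* **(F2)** A subset of $\mathbb N^d$ definable in $(\mathbb N,+,<)$ is a finite disjoint union of sets $b+\mathbb Nv_1+\dots+\mathbb Nv_m$, where $b,v_i\in\mathbb N^d$ and the $v_i$ are linearly independent [GS, ES].
* **(F3)** If $R$ has a finite monomorphic decomposition, then its domain has a linear order and a finite partition into intervals such that every increasing partial map preserving each interval is an isomorphism of substructures [PT, Theorem 1.8].

## 2. Arrays and prime factorization

An **array** is a structure $S$ on a set $F\sqcup(V\times\mathbb Q)$ such that every order automorphism of $\mathbb Q$, acting on the second coordinate and fixing $F$, is an automorphism of $S$. The sets $V\times\{i\}$ are its *columns* and the sets $\{v\}\times\mathbb Q$ are its *rows*. The array is *in $\mathscr C$* if its age is contained in $\mathscr C$.

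An array is **finitary** if $F$ and $V$ are finite. We allow $V=\emptyset$. Finitary arrays have the same ages as Pouzet's almost multichainable structures.

**Extraction.** Let $(\bar e_n)_{n\in\mathbb N}$ be tuples of a common finite or countable length, in a structure whose profile takes finite values. Ramsey's theorem and compactness give a structure that is the union of a quantifier-free indiscernible sequence $(\bar e'_i)_{i\in\mathbb Q}$ with the following property. For $i_1<\dots<i_m$, each finite part of $(\bar e'_{i_1},\dots,\bar e'_{i_m})$ is isomorphic, coordinate by coordinate, to the corresponding part of $(\bar e_{n_1},\dots,\bar e_{n_m})$ for some arbitrarily large $n_1<\dots<n_m$.

By indiscernibility, two different terms can share a point only in a coordinate that is constant along the sequence. So this structure is an array, with $F$ given by the constant coordinates.

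### Factorizations

Fix an array $S$, and put
$$I=(0,1)\cap\mathbb Q,\qquad W=V\times I,\qquad P=S\setminus W.$$
In this section a *set* is a finite subset of $W$. Types are over $P$, and $\equiv$ means $\equiv_P$. Two sets are **similar** if they are isomorphic over $P$.

A *shift* is an automorphism of $S$ induced by an order automorphism of $\mathbb Q$ that fixes everything outside $I$. Write $X\ll Y$ if every column meeting $X$ precedes every column meeting $Y$. The basic observation is
$$\bar x\equiv\bar x',\quad \bar y\equiv\bar y',\quad \bar x\ll\bar y,\quad \bar x'\ll\bar y'\quad\Longrightarrow\quad \bar x\bar y\equiv\bar x'\bar y'.\tag{3}$$
Indeed, after shifting we may assume $\bar x\cup\bar x'\ll\bar y\cup\bar y'$. Every finite subset of $P\cup\bar y$ can be moved into $P$ by an automorphism fixing $\bar x\cup\bar x'$. Hence $\bar x\bar y\equiv\bar x'\bar y$. Symmetrically, $\bar x'\bar y\equiv\bar x'\bar y'$.

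Let $Z$ be the disjoint union of sets $X_1,\dots,X_m$. Choose shifts $g_i$ with $g_iX_i\ll g_jX_j$ for $i<j$. We write
$$Z=X_1\otimes\dots\otimes X_m$$
if the map on $Z$ that agrees with $g_i$ on each $X_i$ is an isomorphism over $P$. By (3), the choice of shifts does not matter. The following rules are immediate from the definition and (3).

* A factorization of $Z$ restricts to a factorization of every subset of $Z$.
* Consecutive factors may be merged, and a factor may be replaced by a factorization of it.
* Isomorphisms over $P$ preserve factorizations. Conversely, the type of a product is determined by the sequence of types of its factors.
* Every set is the product of its intersections with the columns.

A **prime** is a nonempty set that is not a product of two nonempty sets. A prime lies in a single column. Every set has a factorization into primes, and by restriction each of its prime subsets lies in one factor. So the factors are exactly the maximal prime subsets, which we call the **components** of the set. In particular, the union of two intersecting primes is prime.

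Sets $X,Y$, enumerated as $\bar x,\bar y$, **commute** if $(g\bar x,h\bar y)\equiv(g'\bar x,h'\bar y)$ for shifts with $gX\ll hY$ and $h'Y\ll g'X$. A set need not commute with itself. Commutation depends only on similarity classes and passes to subsets. Adjacent commuting factors of a product may be interchanged. If $X\cup Y=X\otimes Y$, then $X$ and $Y$ commute exactly when also $X\cup Y=Y\otimes X$.

A set is **central** if it commutes with every set, or equivalently if each of its components commutes with every prime. The array is **abelian** if any two *dissimilar* primes commute.

**Lemma 2.1.** *Let $S$ be abelian.*

(a) *A prime that commutes with itself is central. Every proper subset of a prime is central.*

(b) *Two sets are similar if and only if they have equally many components in each similarity class.*

(c) *Suppose the arity is at most $r$. If $Y\subsetneq X$ are primes, there is a prime $Y'$ with $Y\subsetneq Y'\subseteq X$ and $|Y'|\le|Y|+r-1$.*

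*Proof.* (a) The first assertion is immediate. For the second, it suffices to show that a prime $Y$ properly contained in a prime $X$ commutes with itself. The primes $X$ and $Y$ are dissimilar, so they commute. Commutation passes to the subset $Y$ of $X$.

(b) Isomorphisms over $P$ preserve components. Conversely, a prime factorization can be sorted by similarity class, by interchanging adjacent dissimilar factors.

(c) Since $X\ne Y\otimes(X\setminus Y)$, some $Z\subseteq X$ with $|Z|\le r$ satisfies $Z\ne(Z\cap Y)\otimes(Z\setminus Y)$. The components of $Z$ contained in $Y$ are central, so they can be moved to the front of a factorization. Hence some component $Z'$ of $Z$ meets both $Y$ and $X\setminus Y$. Take $Y'=Y\cup Z'$. ∎

## 3. Lower bounds

Suppose $G$ is a finite subset of $S$, and $S$ has $N$ subsets of size $n-|G|$ that are pairwise non-isomorphic over $G$. Then
$$\varphi_S(n)\ge N/n^{|G|},\tag{4}$$
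because $G$ has at most $n^{|G|}$ embeddings in an $n$-element structure.

**Lemma 3.1.** *Let $S$ be an array, in any signature, with dissimilar primes $X,Y$ that do not commute. Let $w(m)$ be the number of words of total weight $m$ in two letters of weights $|X|$ and $|Y|$. Then $\varphi_S(n)\ge n^{-g}w(n-g)$ for some constant $g$. In particular, a non-abelian array has at least exponential profile.*

*Proof.* Consider the tuples in $W$ of length at most $|X|+|Y|$ that lie in the rows meeting $X\cup Y$. They form finitely many orbits under shifts. So some finite $G\subseteq P$ distinguishes all their types.

Represent each word by shifted copies of $X$ and $Y$, placed in increasing columns. An isomorphism over $G$ between two such sets preserves the types of tuples of length at most $|X|+|Y|$. It therefore maps components to similar components. As $X$ and $Y$ do not commute, it also preserves the relative order of each copy of $X$ and each copy of $Y$. Hence the two words are equal, and (4) applies.

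The last assertion follows from $w(j(|X|+|Y|))\ge2^j$ and (F1). ∎

From here to the end of Section 4, the signature is finite and has arity at most $r$, where $r\ge2$.

**Lemma 3.2.** *Let $S$ be an abelian array with arbitrarily large primes. Suppose its central primes of size at most $r$ form finitely many similarity classes. Then $\varphi_S$ satisfies (2).*

*Proof.* Central tuples of length at most $r$ have finitely many types. Let a finite set $G\subseteq P$ distinguish them. By the arity bound, every isomorphism over $G$ between central sets is an isomorphism over $P$.

Put $m=\lfloor(n-|G|)/(r-1)\rfloor$. By Lemma 2.1(a) and (c), there are central primes $X_1\subsetneq\dots\subsetneq X_m$ with $|X_1|=1$ and $|X_j|\le j(r-1)$.

Given a partition of $m$, take a shifted copy of $X_j$ for each part $j\ge2$. Add copies of $X_1$ until the total size is $n-|G|$, placing all the copies in different columns. This gives $p(m)$ pairwise dissimilar central sets. Now apply (4) and the inequality $p(m+1)\le2p(m)$. ∎

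Call $\mathscr C$ **$s$-tame** if every array in $\mathscr C$, finitary or not, is abelian and has no prime of size greater than $s$. Call $\mathscr C$ **tame** if it is $s$-tame for some $s$.

**Proposition 3.3.** *If $\mathscr C$ is not tame, then (2) holds.*

*Proof.* By Lemma 3.1 we may assume that all arrays in $\mathscr C$ are abelian. Choose arrays $S_n$ in $\mathscr C$ with primes of size at least $n$.

*Step 1: one array with arbitrarily large primes.* In a nonprincipal ultraproduct of the $S_n$, keep the points represented by sequences in the fixed parts $F_n$, or by sequences $(v_n,i)$ with $i$ constant. They form an array $S$ in $\mathscr C$.

Fix $k$. By Lemma 2.1(c), almost every $S_n$ has a prime of size between $k$ and $k+r$ in column $1/2$. Its primality is certified by a bounded number of witnesses. By applying automorphisms, we can take each witness inside $F_n$ and a fixed finite set of columns outside $I$. By Łoś's theorem, $S$ has a prime of size at least $k$.

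If Lemma 3.2 applies to $S$, we are done. Otherwise $S$ has infinitely many central primes $\bar x^0,\bar x^1,\dots$ of the same length and of different types.

*Step 2: a new array with few types.* After passing to a subsequence, there are tuples $\bar c^n$ in $P$, of a common length less than $r$, such that
$$\bar x^n\not\equiv_{\bar c^n}\bar x^m\qquad(n<m).$$
To obtain them, choose a witness that separates two of the remaining tuples. One type over this witness occurs infinitely often. Select a tuple of another type, and continue among the tuples of the frequent type.

Choose shifted copies $\bar x^n_j$ $(j\in\mathbb N)$ of each $\bar x^n$, all in different columns. By centrality, interchanging $\bar x^n_j$ and $\bar x^n_{j'}$ is an automorphism of the substructure formed by $P$ and all these copies.

Apply extraction to the tuples $(\bar c^n,\bar x^n_0,\bar x^n_1,\dots)$. We obtain an array $S'$ in $\mathscr C$, with terms $(\bar c^i,\bar x^i_0,\bar x^i_1,\dots)$ for $i\in\mathbb Q$, that has three properties:

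* only coordinates of $\bar c^i$ can belong to the fixed part $F'$;
* interchanging $\bar x^i_j$ and $\bar x^i_{j'}$, and fixing everything else, is an automorphism;
* $\bar x^i_j\not\equiv_{\bar c^i}\bar x^{i'}_j$ whenever $i<i'$.

By the first two properties, $S'$ has finitely many types of tuples of each length. By Lemma 3.2, it remains to show that $S'$ has arbitrarily large primes.

*Step 3: the primes of $S'$ are unbounded.* Suppose they have bounded size. Fix $i\in I$ and put $C=\bar c^i\setminus F'$. Each point of $C$ lies in a unique maximal prime, so for some $j$ no prime meets both $C$ and $\bar x^i_j$. The third property gives $C\cup\bar x^i_j\ne C\otimes\bar x^i_j$. Hence some component $Y$ of $\bar x^i_j$ is not central.

Let $Y'$ be the corresponding subset of $\bar x^i_{j'}$, where $j'\ne j$. By Lemma 2.1(a), $Y\cup Y'$ is not prime. So it equals $Y\otimes Y'$ or $Y'\otimes Y$, and by the second property it equals both. Since $Y'$ is similar to $Y$, the prime $Y$ commutes with itself. It is therefore central, a contradiction. ∎

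## 4. The structure of tame classes

Reversing a strand gives a strand. So does applying one permutation of the coordinates to all its terms.

Strands also have the following **sliding property**. If $(\bar b_j)$ is a strand and $h$ is an increasing partial map on its indices, then $\bar b_j\mapsto\bar b_{h(j)}$ is an isomorphism over the complement of the strand. Indeed, this map is a composition of moves of one term to a vacant adjacent position.

**Theorem 4.1.** *If $\mathscr C$ is $s$-tame, there is $k$ such that every member of $\mathscr C$ is a disjoint union of at most $k$ strands of width at most $s$.*

We first find canonical candidates for the terms of the strands.

Let $\bar a,\bar b$ be disjoint tuples of equal length in a structure $A$, and put $D=A\setminus(\bar a\cup\bar b)$. Split the coordinates into two nonempty parts, and write accordingly $\bar a=\bar x\bar y$ and $\bar b=\bar x'\bar y'$. Call $\bar b$ a *partner* of $\bar a$ if every such splitting satisfies
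$$\bar y\equiv_D\bar y'\qquad\text{and}\qquad\bar x\bar y\not\equiv_D\bar x\bar y'.\tag{5}$$

Put $\ell=s(sr+1)+1$. A **cell** is the set of entries of the first term of a strand $(\bar a_0,\dots,\bar a_\ell)$ of width at most $s$ in which $\bar a_1,\dots,\bar a_\ell$ are partners of $\bar a_0$.

**Lemma 4.2.** *Let $(\bar b_0,\dots,\bar b_{sr})$ be a strand of width at most $s$ in any structure $A$. A cell that meets $\bar b_0$ is contained in $\bar b_0$. In particular, distinct cells are disjoint.*

*Proof.* Let the cell be $\bar a_0$, with partners $\bar a_1,\dots,\bar a_\ell$, and suppose it is not contained in $\bar b_0$. It meets at most $s$ terms $\bar b_j$. So for some $j\le(s-1)r$ it meets $\bar b_j$ and misses $\bar b_{j+1},\dots,\bar b_{j+r}$. Write $\bar a_0=\bar x\bar y$, where $\bar x$ enumerates $\bar a_0\cap\bar b_j$. Both parts are nonempty.

By the choice of $\ell$, some partner $\bar a_i=\bar x'\bar y'$ misses all of $\bar b_0,\dots,\bar b_{sr}$. Put $D=A\setminus(\bar a_0\cup\bar a_i)$. Choose $H\subseteq D$ with $|H|<r$ and $\bar x\bar y\not\equiv_H\bar x\bar y'$. Some $\bar b_J$ with $j<J\le j+r$ misses $H$.

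Let $\sigma:A\setminus\bar b_J\to A\setminus\bar b_j$ be the isomorphism that slides each of $\bar b_j,\dots,\bar b_{J-1}$ one step forward. It fixes $\bar y$ and $\bar y'$, and maps $\bar x\cup H$ into $D$. By (5), $\bar y$ and $\bar y'$ have the same type over $\sigma(\bar x\cup H)$. Applying $\sigma^{-1}$, they have the same type over $\bar x\cup H$. This contradicts the choice of $H$. ∎

### Proof of Theorem 4.1

**Step 1: a pseudofinite counterexample.** Partition each $A\in\mathscr C$ into *blocks*, namely its cells and the remaining singletons. Decompose $A$ into as few strands as possible whose terms enumerate blocks. Suppose, for a contradiction, that for each $n$ some $A_n\in\mathscr C$ needs at least $n$ such strands.

Call two blocks *neighbours* if they are consecutive in one of the chosen strands. Call a block an *end* if it has at most one neighbour. Expand $A_n$ by binary relations for "in the same block", "in neighbouring blocks" and "in the same chosen strand". Denote the last one by $E$. Add Skolem functions, and let $T$ be the complete theory of a nonprincipal ultraproduct of these expansions.

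Types, links and cells always refer to the original signature. Links and cells are first-order definable. So every model of $T$ has the following properties.

* **(T1)** Blocks have at most $s$ points, each block lies in one $E$-class, and every cell is a block.
* **(T2)** A block has at most two neighbours, and they lie in its $E$-class. Each enumeration of a block is linked to some enumeration of each neighbour.
* **(T3)** Ends in different $E$-classes have no linked enumerations.
* **(T4)** A nonempty definable family of $t$-element sets that carries a definable linear order has a first and a last member. Parameters are allowed.

Property (T3) comes from minimality, since otherwise two strands could be concatenated. Property (T4) holds because the $A_n$ are finite. In addition, every model of $T$ has infinitely many $E$-classes, each containing an end, and its reduct to the original signature has its age in $\mathscr C$.

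**Step 2: an array of models.** Take an Ehrenfeucht–Mostowski model of $T$ generated by an indiscernible sequence of pairwise $E$-inequivalent points, each lying in an end. Index the sequence by the linear order
$$\mathbb N+(\mathbb Q\times\mathbb Z)+\mathbb N^*,$$
where the middle part is ordered lexicographically and $\mathbb N^*$ is the reverse of $\mathbb N$.

Let $F$ be the Skolem hull of the *outer* generators, those indexed by $\mathbb N$ and $\mathbb N^*$. Let $M_i$ be the hull of the outer generators and those indexed by $\{i\}\times\mathbb Z$. All these hulls are elementary submodels.

Finitely many elements involve only finitely many generators. An initial segment of the middle generators involved can be moved into $\mathbb N$, and a final segment into $\mathbb N^*$, keeping the other generators involved fixed and preserving the order.

It follows that $M_i\cap M_j=F$ for $i\ne j$. Hence the canonical isomorphisms between the $M_i$ turn the reduct of $\bigcup_iM_i$ into an array in $\mathscr C$, with fixed part $F$ and columns $M_i\setminus F$. The same observation moves any finite subset of $P$ into $F$, keeping a given finite subset of $W$ fixed. Therefore
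$$\equiv_P\ \text{ and }\ \equiv_F\ \text{ agree on tuples of }W.\tag{6}$$

Put $M=M_{1/2}$ and $U=M\setminus F$. Since primes have size at most $s$, the column $U$ is partitioned into maximal primes. Let $\bar a_0$ enumerate the one containing the generator indexed by $(1/2,0)$, and let $t$ be its length.

Translating the indices in $\{1/2\}\times\mathbb Z$ by $1$ induces an automorphism $\tau$ that preserves $M$ and fixes $P$ pointwise. Put $\bar a_z=\tau^z\bar a_0$ for $z\in\mathbb Z$. These maximal primes are distinct, since otherwise one of them would contain infinitely many generators.

Let $\mathcal D$ be the family of all maximal primes in $U$ that are similar to $\bar a_0$. We always enumerate a member of $\mathcal D$ so that it has the type of $\bar a_0$. We will contradict (T3) in $M$.

**Claim 1.** *Distinct members $\bar a,\bar b$ of $\mathcal D$ are partners in $M$. If $\bar a_0$ is central, they are also linked in $M$.*

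Split $\bar a=\bar x\bar y$ and $\bar b=\bar x'\bar y'$, and let $Z\subseteq U\setminus(\bar a\cup\bar b)$ be finite. The set $\bar y$ is central by Lemma 2.1(a), and no prime meets both $\bar y$ and $Z$. So $\bar y\cup Z=\bar y\otimes Z$, and likewise $\bar y'\cup Z=\bar y'\otimes Z$. Since $\bar y\equiv\bar y'$, we get $\bar y\equiv_{F\cup Z}\bar y'$. This is the first half of (5). If $\bar a_0$ is central, the same argument applies to $\bar a$ and $\bar b$ themselves, and shows that they are linked.

Finally, $\bar x\bar y$ is prime and $\bar x\bar y'$ is not. By (6) they have different types over $F$. This proves the claim.

If $\bar a_0$ is central, Claim 1 shows that every member of $\mathcal D$ is a cell of $M$, hence a block. Then $\bar a_0$ and $\bar a_1$ are linked ends in different $E$-classes, contradicting (T3).

**Step 3: the non-central case.** We may now assume that $\bar a_0$ does not commute with itself. By Lemma 2.1(a), every prime in $U$ similar to $\bar a_0$ is maximal, so it belongs to $\mathcal D$.

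For distinct $\bar a,\bar b\in\mathcal D$, the union is exactly one of $\bar a\otimes\bar b$ and $\bar b\otimes\bar a$. Write $\bar a<\bar b$ in the first case. Factoring the union of three members shows that $<$ is a linear order. The type of $\bar a\bar b$ takes two different values, according as $\bar a<\bar b$ or $\bar b<\bar a$.

By (6), some finite $G\subseteq F$ distinguishes these two types, and also distinguishes the types of all the enumerations of $\bar a_0$. Thus, on members of $\mathcal D$, the permitted enumerations and the order are given by formulas with parameters in $G$.

**Claim 2.** *Let $\bar a<\bar b$ in $\mathcal D$, and let $Z\subseteq M\setminus(\bar a\cup\bar b)$. If $Z$ contains a member of $\mathcal D$ lying between $\bar a$ and $\bar b$, then $\bar a\not\equiv_{G\cup Z}\bar b$. Otherwise $\bar a\equiv_{F\cup Z}\bar b$.*

The first assertion follows from the choice of $G$. For the second, we may assume that $Z$ is a finite subset of $U$. In a prime factorization of $\bar a\cup\bar b\cup Z$, both $\bar a$ and $\bar b$ are factors. The factors between them are dissimilar to them, so they can be moved out of the way. This gives a factorization $Z_1\otimes\bar a\otimes\bar b\otimes Z_2$. Its restrictions $Z_1\otimes\bar a\otimes Z_2$ and $Z_1\otimes\bar b\otimes Z_2$ have the same type, which proves the claim.

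By Claim 2, consecutive members of $\mathcal D$ are linked in $M$. Moreover, the members strictly between $\bar a$ and $\bar b$ are exactly the $t$-element sets $Z\subseteq M\setminus(\bar a\cup\bar b)$ with $\bar a\not\equiv_{G\cup Z}\bar b$. So every interval $[\bar a,\bar b]$ of $\mathcal D$ is a definable linear order in $M$.

The sequence $(\bar a_z)$ is strictly monotone, because $\tau$ preserves types. Let $\mathcal D'$ be its convex hull in $\mathcal D$. By (T4), each member of $\mathcal D'$ has an immediate predecessor and an immediate successor in $\mathcal D'$. Together with its next $\ell$ successors it forms a strand. By Claim 1 it is a cell, hence a block.

**Claim 3.** *Every neighbour of a block $\bar a\in\mathcal D'$ is its immediate predecessor or successor in $\mathcal D$.*

Enumerate the neighbour as a tuple $\bar c$ linked to $\bar a$. The elementary submodel $F$ contains the neighbours of every block that it meets, so $\bar c$ misses $F$.

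Choose $\bar d<\bar a<\bar e$ in $\mathcal D$, with $\bar d$ and $\bar e$ disjoint from $\bar c$. We have $\bar d\not\equiv_{G\cup\bar a}\bar e$, so the link gives $\bar d\not\equiv_{G\cup\bar c}\bar e$. By Claim 2, the set $\bar c$ belongs to $\mathcal D$. Its enumeration is a permitted one, since $\bar c\equiv_G\bar a$. As $\bar a$ and $\bar c$ are linked, Claim 2 shows that no member of $\mathcal D$ lies between them. This proves the claim.

The blocks $\bar a_0$ and $\bar a_1$ lie in different $E$-classes. By (T4), the closed interval between them contains consecutive members $\bar a<\bar b$ in different $E$-classes. They are not neighbours, by (T2). So both are ends, by Claim 3. They are linked, which contradicts (T3). This proves Theorem 4.1. ∎

**Lemma 4.3.** *Suppose every member of a hereditary class $\mathscr C$ is a disjoint union of at most $k$ strands of width at most $k$. Then $\varphi_{\mathscr C}(n)=O(n^k)$, and $\mathscr C$ is a finite union of ages of abelian finitary arrays.*

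*Proof.* The *template* of a decomposition is the labelled substructure formed by the first $r$ terms of each strand, keeping all the terms of shorter strands. There are finitely many templates. By sliding, a structure is determined by its template and the lengths of its strands. This gives the bound on the profile.

Fix a template with $q$ strands of length $r$. The vectors of lengths of these strands that occur in $\mathscr C$ form a down-closed subset of $\{r,r+1,\dots\}^q$. By Dickson's lemma, this subset is a finite union of products of initial intervals, each finite or infinite.

For each product, give the strands of bounded length their maximal length, and index the other strands by $\mathbb Q$, with relations prescribed by the template. The result is a finitary array. Its age consists of the substructures of the members given by that product. It is abelian by Lemma 3.1. ∎

## 5. Isomorphism is piecewise linear

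In this section the signature is arbitrary.

**Theorem 5.1.** *If $\mathscr C$ is a finite union of ages of abelian finitary arrays, then its generating series has the form (1).*

Let $S$ be an abelian finitary array. Primes lie in columns, so they form finitely many similarity classes. Choose representatives $X_1,\dots,X_d$. For finite $Z\subseteq W$, let $\nu(Z)\in\mathbb N^d$ count the components of $Z$ in each class. The vector $\nu(Z)$ is the sum of the contributions of the columns.

Fix $G\subseteq F$. By Lemma 2.1(b), the isomorphism type of $G\cup Z$ depends only on $u=\nu(Z)$. Denote it by $A(u)$, and call the map $u\mapsto A(u)$ a *chart*. It is defined on all of $\mathbb N^d$, and
$$|A(u)|=|G|+\sum_iu_i|X_i|.$$
The charts for the finitely many choices of $G$ cover the age of $S$. The difficulty is that different vectors can give isomorphic structures.

For finite structures $B$ and $A$, let $f_B(A)$ be the number of subsets of $A$ isomorphic to $B$.

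**Lemma 5.2.** *For each chart and each $B$, the function $f_B(A(u))$ is a polynomial in $u$.*

*Proof.* Realize $A(u)$ as $G$ together with $u_1$ shifted copies of $X_1$, then $u_2$ copies of $X_2$, and so on, in increasing columns. Count the copies of $B$ that meet exactly $m_i$ copies of $X_i$ for each $i$. Their number is a constant times $\prod_i\binom{u_i}{m_i}$. Sum over all $m$ with $\sum m_i\le|B|$. ∎

**Lemma 5.3.** *Let $A$ and $A'$ be charts, possibly of different arrays. Then*
$$\mathcal E=\{(u,v):A(u)\cong A'(v)\}$$
*is the intersection of $\mathbb N^{d+d'}$ with a finite union of affine subspaces of $\mathbb Q^{d+d'}$.*

*Proof.* Primed symbols refer to the second chart. Let $\mathcal Z\subseteq\mathbb Q^{d+d'}$ be the common zero set of the polynomials $f_B(A(u))-f_B(A'(v))$. Finite structures that embed in each other are isomorphic, so $\mathcal E=\mathcal Z\cap\mathbb N^{d+d'}$. By Hilbert's basis theorem, $\mathcal Z$ is defined by polynomials of degree at most some $D\ge1$.

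Fix $(u,v)\in\mathcal E$. We will find an affine subspace through $(u,v)$ that is contained in $\mathcal Z$ and belongs to a finite list independent of $(u,v)$.

Use an isomorphism to identify realizations $G\cup Z$ of $A(u)$ and $G'\cup Z'$ of $A'(v)$. Put $\Omega=Z\cap Z'$. For $T\subseteq\Omega$ define
$$\delta(T)=(u,v)-\big(\nu(Z\setminus T),\,\nu'(Z'\setminus T)\big).$$
Deleting $T$ shows that $(u,v)-\delta(T)\in\mathcal E$.

Join two points of $\Omega$ if they share a column in either array. The closed neighbourhood $N[a]$ of a point in this graph has at most $h=|V|+|V'|+1$ elements. The vectors $\delta(T)$ with $|T|\le h$ lie in a finite set $\Lambda$ that depends only on the charts.

Say that $\lambda\in\Lambda$ *occurs at* $a$ if $\lambda=\delta(T)$ for some $T\subseteq N[a]$. Call $\lambda$ *frequent* if it occurs at $D|\Lambda|h^3$ or more points. Let $\lambda_1,\dots,\lambda_q$ be the frequent vectors, and let $L$ be their linear span.

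*First, $(u,v)+L\subseteq\mathcal Z$.* Balls of radius $3$ have at most $h^3$ points. So we can greedily choose $D$ occurrences of each frequent vector, with all the chosen points at pairwise distance at least $4$. No column of either array meets two of the corresponding sets $T$. Hence $\delta$ is additive on their unions, and
$$(u,v)-\sum_{i=1}^qt_i\lambda_i\in\mathcal Z\qquad\text{for all }t\in\{0,\dots,D\}^q.$$
A polynomial of degree at most $D$ that vanishes on this grid vanishes identically. This proves the inclusion.

*Second, $(u,v)$ differs from an element of $L$ by a bounded integer vector.* Enumerate $\Omega$ as $a_1,a_2,\dots$, and put $T_j=\{a_1,\dots,a_j\}$. The effect of deleting $a_j$ depends only on what remains in its two columns. Thus
$$\delta(T_j)-\delta(T_{j-1})=\delta(T_j\cap N[a_j])-\delta(T_{j-1}\cap N[a_j]).$$
Both vectors on the right occur at $a_j$. They are both frequent for all but at most $D|\Lambda|^2h^3$ values of $j$. Summing over $j$ shows that $\delta(\Omega)$ differs from an element of $L$ by a bounded integer vector. The vector $(u,v)-\delta(\Omega)$ is bounded as well, since $Z\setminus\Omega\subseteq G'$ and $Z'\setminus\Omega\subseteq G$.

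So $(u,v)+L=b+L$, where $b$ is a bounded integer vector and $L$ is spanned by a subset of $\Lambda$. There are only finitely many such affine subspaces. ∎

*Proof of Theorem 5.1.* Number the finitely many charts. Represent each isomorphism type in $\mathscr C$ by the first chart in which it occurs, and by its lexicographically least vector in that chart. By Lemma 5.3, the representatives in each chart form a set definable in $(\mathbb N,+,<)$.

By (F2), the generating series is a finite sum of terms $x^b/\prod_{i=1}^q(1-x^{a_i})$ with $a_i\ge1$. If $a$ is a common multiple of the $a_i$, this denominator divides $\prod_{i=1}^q(1-x^{ia})$. Hence the series has the form (1). ∎

**Proof of Theorem A.** If $\mathscr C$ is not tame, Proposition 3.3 gives (2). If it is tame, Theorem 4.1 gives the decompositions into strands. Whenever such decompositions exist, Lemma 4.3 and Theorem 5.1 give (1). The cases exclude each other, because the bound (2) is superpolynomial. ∎

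Lemma 3.1 and Theorem 5.1 also show that an almost multichainable structure has polynomial or exponential growth. This answers the first question in Problem 7 of [Po].

## 6. Proof of Theorem B

Suppose first that the arity is at most $r$. Tuples of length at most $r$ have finitely many types, and finitely many relations distinguish them. The reduct to those relations has the same isomorphisms between substructures, so Theorem A applies.

Now suppose that the kernel $K$ of $R$ is finite. We show that $R$ has the age of a finitary array. This reduction is due to Pouzet, who outlines a proof in [Po]. We give a complete proof, using counting functions in the spirit of Cameron's age algebra.

**Step 1: deleting finitely many points outside $K$ preserves the age.** For $B$ in the age, let $\kappa_R(B)$ be the intersection of all copies of $B$ in $R$. Then $K=\bigcup_B\kappa_R(B)$. The number $|\kappa_R(B)|$ is the minimum of $|\kappa_A(B)|$ over the finite substructures $A$ that contain a copy of $B$. So it depends only on the age.

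If $R'\subseteq R$ has the same age, then $\kappa_{R'}(B)\supseteq\kappa_R(B)$, and equality follows. Hence $R'$ has kernel $K$, and we may delete points outside $K$ one at a time.

**Step 2: an array with finite fixed part.** Choose a countably infinite substructure $\{b_1,b_2,\dots\}$ with the age of $R$. By Step 1, there are copies of $(b_1,\dots,b_n)$, one for each $n$, that are pairwise disjoint outside $K$. Extend them arbitrarily to infinite tuples and apply extraction. The resulting array $S$ has the age of $R$, and $|F|\le|K|$.

Write $S$ as the union of finitary subarrays $S_1\subseteq S_2\subseteq\cdots$, each with fixed part $F$. They are abelian by Lemma 3.1.

**Step 3: the ages of the $S_n$ stabilize.** Regard the $f_B$ as functions on the finite substructures of $S_n$ that contain $F$, and let $\mathcal R_n$ be the $\mathbb Q$-algebra they generate. By Lemma 5.2, $\mathcal R_n$ embeds in a polynomial ring, so it is a domain. Restriction gives a homomorphism $\mathcal R_{n+1}\to\mathcal R_n$.

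Suppose $B$ embeds in $S_{n+1}$ but not in $S_n$. Then $f_B$ is nonzero in $\mathcal R_{n+1}$ and restricts to zero. If $f_{B_1},\dots,f_{B_d}$ are algebraically independent in $\mathcal R_n$, then together with $f_B$ they are algebraically independent in $\mathcal R_{n+1}$. Indeed, given a nontrivial relation, we could cancel the largest common power of $f_B$ and then restrict, obtaining a nontrivial relation in $\mathcal R_n$.

Suppose the ages increase infinitely often. Then for every $d$ there are $d$ algebraically independent functions $f_{B_i}$ on the age of $R$. Put $c=\max|B_i|$. A monomial of degree at most $m$ in these functions is a linear combination of functions $f_B$ with $|B|\le cm$, as one sees by classifying tuples of copies according to their union. Hence
$$\sum_{j\le cm}\varphi_R(j)\ge\binom{m+d}{d}\qquad\text{for all }m.$$
For large $d$ this contradicts the polynomial bound.

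So $R$ has the age of some $S_n$, and Theorem 5.1 gives (1).

In both cases the profile is eventually a quasi-polynomial. It is nondecreasing by (F1), so its leading coefficient is constant. Thus $\varphi_R(n)\sim an^d$. ∎

## 7. The finite basis theorem

Fix a finite signature of arity at most $r\ge2$, and put $\rho=\max(r,3)$. An **obstruction** is an array with $|V|\le\rho$ and $|F|\le r2^\rho$ that satisfies one of the following conditions.

* **(α)** Two dissimilar points do not commute.
* **(β)** $|V|\ge2$, and $\bar x_i\bar y_i\not\equiv_F\bar x_i\bar y_j$ for every splitting of $V$ into nonempty parts $\bar x,\bar y$ and all $i\ne j$. Here subscripts indicate columns.

Under (β), the columns in $W$ are prime. An array is determined by $F$ and $r$ of its columns, so there are finitely many obstructions up to isomorphism.

**Lemma 7.1.** *If $\mathscr C$ is not $1$-tame, there is an obstruction in $\mathscr C$.*

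*Proof.* Take an array showing that $\mathscr C$ is not $1$-tame. Either it satisfies (α), or dissimilar points commute and there is a prime of size at least $2$. In the second case, let $X$ be a smallest such prime. We claim that $|X|\le\rho$.

Suppose not. Then every subset of $X$ of size at most $\rho$ is a product of points. For distinct $x,y\in X$, write $x\prec y$ if $\{x,y\}=x\otimes y$ and the two points do not commute. If $x\prec y\prec z$, then the three points are similar, so $x$ and $z$ do not commute. The factorization of $\{x,y,z\}$ then gives $x\prec z$. So $\prec$ is a strict partial order, and incomparable points commute.

Let $x_1,\dots,x_m$ be a linear extension of $\prec$. A subset of size at most $r$ is the product of its points in some order extending $\prec$. Any two linear extensions differ by interchanges of adjacent incomparable elements. So the subset is also the product of its points in the order $x_1,\dots,x_m$. By the arity bound, $X=x_1\otimes\dots\otimes x_m$. This contradiction proves the claim.

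Now keep only the rows of the two points in (α), or the rows of $X$, restricted to $I\cong\mathbb Q$. Fewer than $2^\rho$ inequalities of types certify (α) or the primality of $X$. Choose a witness in $P$ for each, and take their union as the new fixed part. The result is an obstruction. ∎

**Lemma 7.2.** *An obstruction has no finite monomorphic decomposition.*

*Proof.* Suppose it has one. Then its profile is polynomially bounded. So it is abelian by Lemma 3.1, and it satisfies (β).

Let $A_n$ consist of $F$ and $n$ columns in $W$. These columns form a strand. Any two of them are partners, by Lemma 2.1(a) and (β). Taking $s=\rho$ in the definition of cells, all but at most $\ell$ of the columns are cells.

By (F3), $A_n$ is a disjoint union of a bounded number of strands of width $1$. So for large $n$, some point of one of these cells begins a strand of width $1$ with $sr+1$ terms. The cell has at least two points, which contradicts Lemma 4.2. ∎

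We use the following relations from [OP1]. In a structure $R$, put $x\simeq_ky$ if $H\cup\{x\}\cong H\cup\{y\}$ for every $H\subseteq R\setminus\{x,y\}$ with $|H|\le k$. Put $x\simeq y$ if this holds for every $k$.

These are equivalence relations. To check transitivity, let $x\simeq_ky\simeq_kz$. The only case that is not immediate is $H=H'\cup\{y\}$, and there
$$H'\cup\{x,y\}\cong H'\cup\{x,z\}\cong H'\cup\{y,z\}.$$

Points in one part of a monomorphic decomposition are $\simeq$-equivalent. Conversely, exchanging points one at a time shows that the $\simeq$-classes form a monomorphic decomposition. So $R$ has a finite monomorphic decomposition exactly when $\simeq$ has finitely many classes.

**Proof of Theorem C.** By Lemma 7.2, each obstruction has two points in one row that are $\simeq_k$-inequivalent for some $k$. By applying automorphisms, all points of that row are pairwise $\simeq_k$-inequivalent. There are finitely many obstructions, so we can fix one $k$ that works for all of them.

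Let $R$ have no finite monomorphic decomposition. Its finite substructures then have unboundedly many $\simeq$-classes. The points of a strand of width $1$ are $\simeq$-equivalent, so by Theorem 4.1 the age of $R$ is not $1$-tame. By Lemma 7.1, it contains the age of an obstruction. Hence $\simeq_k$ has infinitely many classes in $R$.

Start with an infinite set $J$ of pairwise $\simeq_k$-inequivalent points. At stage $n$, choose distinct $x_n,y_n\in J$ and a set $H_n$ of size at most $k$ that separates them. Then replace $J$ by an infinite subset, disjoint from $H_n\cup\{x_n,y_n\}$, on which the isomorphism type of $H_n\cup\{z\}$ does not depend on $z$. For $n<m$ we obtain
$$H_n\cup\{x_n\}\not\cong H_n\cup\{y_n\},\qquad H_n\cup\{x_m\}\cong H_n\cup\{y_m\}.\tag{7}$$

Enumerate each $H_n$. By Ramsey's theorem, we may assume that the tuples $(x_n,y_n,H_n)$ have a common length, and that all increasing subsequences of $r$ of them satisfy the same relations and equalities. Their union $R'\subseteq R$ is then determined up to isomorphism by the first $r$ tuples. These have length at most $k+2$. So there are only finitely many possibilities for $R'$ as $R$ varies.

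The structure $R'$ has no finite monomorphic decomposition. Otherwise there would be $n<m$ with $x_n\simeq x_m$ and $y_n\simeq y_m$ in $R'$, contradicting (7).

Let $\mathfrak A$ consist of the minimal structures $R'$ under embedding, with one representative for each class of mutually embeddable structures. Finite monomorphic decompositions pass to substructures, so $\mathfrak A$ has the required property. ∎

**Proof of Corollary D.** By Theorem 4.1 and Lemma 4.3, the class is not $1$-tame. So it contains the age of an obstruction. In case (α), Lemma 3.1 gives the lower bound $n^{-O(1)}2^n$.

In case (β), there is a prime $X$ of size $t$ with $2\le t\le r$. Because of the linear order, no point commutes with itself. Hence $X$ does not commute with its one-point subsets. Apply Lemma 3.1 with weights $1$ and $t$. Here $w(m)=w(m-1)+w(m-t)$, so $w(m)$ has order $\alpha_t^m\ge\alpha_r^m$.

For optimality, take the ordered $r$-uniform hypergraphs whose edges are pairwise disjoint intervals. This class is hereditary. Its profile counts the compositions of $n$ into parts $1$ and $r$, so it has order $\alpha_r^n$. ∎
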